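\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\R{{\mathbf R}}
\def\Z{{\mathbf Z}}
\def\eps{\varepsilon}
\def\dd{\,\mathrm d}
\def\En{\mathcal E}
\def\Kc{\mathcal K}
\def\Ic{\mathcal I}
\def\Vc{\mathcal V}
\def\Mc{\mathcal M}
\def\Dc{\mathcal D}
\def\Cc{\mathcal C}
\def\Nc{\mathcal N}
\def\Hc{\mathcal H}
\def\Bb{\mathbb B}
\def\tr{\tilde\rho}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dv}{div}

\title[Drops and bubbles for NLS with competing nonlinearities]{From nonlinear Schr\"odinger equations with competing nonlinearities to the free boundary Euler equations with surface tension}
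\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 35Q55; Secondary: 35B25, 35R35, 76B45.}
\keywords{nonlinear Schr\"odinger equation, non-vanishing conditions at infinity, sharp interface limit, surface tension, bubbles, quantum droplets}

\begin{document}
\begin{abstract}
Schr\"odinger equations with competing nonlinearities, such as the cubic-quintic equation and the equation of quantum droplets, have a liquid state that coexists with the vacuum. We prove that at large scales this liquid moves according to the incompressible Euler equations with a free boundary and surface tension. The result covers drops, and bubbles in a non-vanishing background, in 2D and 3D. It holds with explicit rates, for well-prepared finite energy data, on every compact time interval on which the Euler flow is smooth. The flow may be rotational and the Hamiltonian may be sign-indefinite. In particular, large spherical bubbles in 3D obey the Rayleigh--Plesset equation. The main tool is a corrector to the modulated energy, built from the solution itself, which replaces the dissipation used in earlier sharp interface limits.
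\end{abstract}
\maketitle

\section{Introduction}
We study the large scale dynamics of the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\partial_t\psi=-\frac12\Delta\psi+f(|\psi|^2)\psi
\end{equation}
on $\R^d$, $d=2,3$, when $f$ is focusing at low intensities and defocusing at high ones. The potential energy density, a primitive of $f$, may then have two wells of almost equal depth: the vacuum, and a positive density that we normalize to $1$. A wave function with $|\psi|\to1$ at infinity can enclose large regions of vacuum, called \emph{bubbles}. A wave function vanishing at infinity can form large \emph{drops}. In the physics of superfluids, nonlinear optics and Bose mixtures such states are treated as a liquid with surface tension \cite{JPR,JR,NMT,Petrov}. Our aim is to justify this description.

Let $F$ be a potential with wells of equal depth at $0$ and $1$, and let $f=F_\eps'$, where
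\[
F_\eps(\rho)=F(\rho)+\eps p_\infty(1-\rho)^2,\qquad p_\infty\in\R .
\]
We observe \eqref{eq:NLS} at lengths $\eps^{-1}$ and times $\eps^{-3/2}$. In these units the equation and its Hamiltonian are
\begin{gather}
i\sqrt\eps\,\partial_t\psi=-\frac\eps2\Delta\psi+\frac1\eps F_\eps'(|\psi|^2)\psi,\label{eq:NLSeps}\\
\Hc_\eps(\psi)=\int_{\R^d}\frac\eps2|\nabla\psi|^2+\frac1\eps F_\eps(|\psi|^2)\dd x.\notag
\end{gather}
For $p_\infty<0$ the Hamiltonian is sign-indefinite.

In the limit $\eps\to0$ the liquid occupies an open set $\Omega_t$ with compact boundary $\Sigma_t$. Let $s(t,\cdot)$ be the signed distance to $\Sigma_t$, positive in $\Omega_t$. The limit system is
\begin{equation}\label{eq:Euler}
\begin{cases}
\partial_tv+v\cdot\nabla v+\nabla p=0,\quad \dv v=0&\text{in }\Omega_t,\\
\partial_ts+v\cdot\nabla s=0,\quad p=-\sigma\Delta s&\text{on }\Sigma_t,
\end{cases}
\qquad \sigma=\int_0^1\sqrt{2F(a^2)}\dd a .
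\end{equation}
These are the incompressible Euler equations with a free boundary and surface tension $\sigma$. For their local well-posedness see \cite{CS,SZ}.

\subsection{Previous results}
The Cauchy problem for \eqref{eq:NLS} with $|\psi|\to1$ at infinity was solved in the energy space by G\'erard \cite{Gerard} for the Gross--Pitaevskii equation. Antonelli, Hientzsch and Marcati \cite{AHM} treat general energy-subcritical nonlinearities of Kato type, including competing ones and sign-indefinite Hamiltonians. The 3D cubic-quintic equation is covered by \cite{KOPV}. These results provide the solutions, but do not describe their motion.

The static theory of drops and bubbles is well developed. Stationary bubbles and their instability are studied in \cite{BGMP,dB}, and large stationary drops in \cite{LRN}. The perimeter arises as the $\Gamma$-limit of the energy of $|\psi|$ by \cite{Modica}. Hydrodynamic limits have been obtained by the modulated energy method of \cite{Brenier}, see for instance \cite{LZ,GLT}. There the limit density is smooth and no interface is present.

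Sharp interface limits with a moving interface are mostly known for dissipative models. Fischer, Laux and Simon \cite{FLS} introduced a relative energy for the Allen--Cahn equation. It builds on the stability estimates of Jerrard and Smets \cite{JS} for the binormal flow and of Fischer and Hensel \cite{FH} for viscous two-phase flow. It was extended to Navier--Stokes/Allen--Cahn systems in \cite{HL,AFM}, where viscosity and the relaxation of the phase field absorb several error terms. Among conservative models, Jerrard \cite{Je11} treated interfaces for semilinear wave equations. For Gross--Pitaevskii vortex filaments, which have codimension two, see \cite{Je02,dPJMW}. To our knowledge, \eqref{eq:Euler} has not been derived before from \eqref{eq:NLS} or from another inviscid fluid model of Korteweg type.

\subsection{The convergence result}
We make the following hypotheses on the potential.

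\begin{assumption}\label{ass:W}
The function $W(a):=F(a^2)$ is smooth on $[0,\infty)$, and
\begin{enumerate}
\item $W(0)=W'(0)=W(1)=0$, $W''(0)>0$, $W''(1)>0$, and $W>0$ away from $0$ and $1$;
\item for $a\ge2$ one has $a^4+|aW'(a)|\le CW(a)$, and also $W(a)\le Ca^6$ if $d=3$.
\end{enumerate}
\end{assumption}

\begin{example}
For $F(\rho)=\rho(1-\rho)^2$ we get $F_\eps(\rho)=(\rho+\eps p_\infty)(1-\rho)^2$, the cubic-quintic equation near coexistence of the two phases. For $F(\rho)=\rho-3\rho^2+2\rho^{5/2}$ we get the equation of quantum droplets \cite{Petrov}, which is energy-subcritical in 3D.
\end{example}

\begin{assumption}\label{ass:E}
$(\Omega_t,v,p)$ is a solution of \eqref{eq:Euler} on $[0,T]$, smooth up to the boundary, and the $\Sigma_t$ form a smooth family of compact embedded hypersurfaces. One of the following holds for the vacuum region $\Omega_t^c=\R^d\setminus\overline{\Omega_t}$.
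\begin{enumerate}
\item[(D)] $d=2,3$, $\Omega_t$ is bounded, $\Omega_t^c$ is connected, and $p_\infty=0$.
\item[(B2)] $d=2$, $\Omega_t^c$ is bounded and connected, and $|p|+|\partial_tp|\le C$.
\item[(B3)] $d=3$, $\Omega^c_t$ is bounded, and $|p-p_\infty|+|\partial_tp|\le C|x|^{-1}$ for large $|x|$.
\end{enumerate}
In cases \emph{(B2)} and \emph{(B3)}, $|v|+|\nabla v|+|\partial_tv|+|\nabla p|\le C|x|^{-2}$ for large $|x|$.
\end{assumption}

In case (B3) there may be several bubbles, and their volumes may vary. The rate of convergence will be
\begin{equation}\label{eq:rate}
\delta_\eps=\eps\ \text{ in case (D)},\qquad \delta_\eps=|\log\eps|^{-1}\ \text{ in case (B2)},\qquad \delta_\eps=\sqrt\eps\ \text{ in case (B3)}.
\end{equation}

The phase space is $H^1(\R^d)$ for drops. For bubbles it is the energy space
\[
\mathbb E=\{\psi\in L^1_{\rm loc}:\ \nabla\psi\in L^2,\ |\psi|-1\in L^2\}
\]
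with the metric of \cite{AHM}. A \emph{finite energy solution} of \eqref{eq:NLSeps} is a distributional solution which is continuous in time with values in this space, conserves $\Hc_\eps$, and satisfies $F_\eps'(|\psi|^2)\psi\in L^2_{\rm loc}$ in space-time. We associate with it
\[
a=|\psi|,\quad \rho=a^2,\quad j=\sqrt\eps\,\IM(\overline\psi\nabla\psi),\quad \Lambda=\frac ja,\quad \phi=\frac1\sigma\int_0^{\min\{a,1\}}\sqrt{2W},
\]
with $\Lambda=0$ where $a=0$.

Let $\chi(t,\cdot)$ be the indicator function of $\Omega_t$ and let $n=\nabla s$. Fix $\ell\in(0,1)$ such that $s$ is smooth on $\{|s|\le4\ell\}$. Fix a smooth even function $\vartheta$, nonincreasing on $[0,\infty)$ and positive exactly on $(-\ell,\ell)$, with $\vartheta(0)=1$ and $\vartheta''(0)<0$. Put $\xi=\vartheta(s)n$, and extend $v$ to $\R^d$ as in Lemma \ref{lem:ext}. We measure the distance between the two flows by $\En=\Kc+\Ic+\Vc$, where
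\begin{equation}\label{eq:E}
\begin{gathered}
\Kc=\frac12\int|\Lambda-av|^2\dd x,\qquad \Vc=\int|\phi-\chi|\min\{|s|,1\}\dd x,\\
\Ic=\int\frac\eps2|\nabla a|^2+\frac1\eps W(a)-\sigma\,\xi\cdot\nabla\phi\dd x.
\end{gathered}
\end{equation}
All three terms are non-negative. The first is the usual modulated kinetic energy, and the other two are those of \cite{FLS}.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:W} and \ref{ass:E} hold. There exist $c_0,C_0>0$ with the following property. Let $0<\eps\le c_0$ and let $\psi$ be a finite energy solution of \eqref{eq:NLSeps} on $[0,T']$, where $T'\le T$. Suppose that
\[
\En(0)\le c_0\ \text{ in cases \emph{(D)} and \emph{(B2)}},\qquad \En(0)\le c_0\eps^{2/5}\ \text{ in case \emph{(B3)}}.
\]
Then, for all $t\in[0,T']$,
\begin{equation}\label{eq:main}
\En(t)\le C_0\big(\En(0)+\delta_\eps\big).
\end{equation}
Consequently, for every bounded set $K$ and every $\varphi\in C_c^1(\R^d)$,
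\begin{multline}\label{eq:conv}
\|\rho-\chi\|_{L^1(K)}+\|j-\chi v\|_{L^1(K)}+\left|\int\Big(\frac\eps2|\nabla a|^2+\frac1\eps W(a)\Big)\varphi\dd x-\sigma\int_{\Sigma_t}\varphi\right|\\
\le C_{K,\varphi}\big(\En(0)+\delta_\eps\big)^{1/2}.
\end{multline}
\end{theorem}

\begin{remark}
Suppose that $|f(\rho)|+|\rho f'(\rho)|\le C(1+\rho^\alpha)$, with $\alpha<2$ if $d=3$. Then every datum in $H^1$, respectively $\mathbb E$, generates a maximal finite energy solution, by \cite{Kato} and \cite{AHM} respectively. For $d=3$ the required space-time integrability follows from the Strichartz bounds on $\nabla\psi$. The solution continues as long as its $H^1$ norm, respectively $\|\nabla\psi\|_{L^2}+\||\psi|-1\|_{L^2}$, stays bounded. By \eqref{eq:main}, the solutions in Theorem \ref{thm:main} therefore exist on all of $[0,T]$. For the energy-critical cubic-quintic equation in 3D, see \cite{Zhang,KOPV}.
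\end{remark}

\subsection{Well-prepared data}
The hypothesis on $\En(0)$ involves no symmetry, no higher regularity and no lower bound on $|\psi|$ in the liquid. For drops, $\En(0)\to0$ as soon as $\rho\to\chi$ in $L^1$, $j\to\chi v$ in distributions and $\Hc_\eps(\psi)\to\frac12\int_{\Omega_0}|v|^2+\sigma|\Sigma_0|$ at time zero. This can be read off from \eqref{eq:KI} below. Our second result shows that Theorem \ref{thm:main} reaches rotational flows as well as potential ones.

\begin{theorem}\label{thm:data}
Let Assumptions \ref{ass:W} and \ref{ass:E} hold, and let the vorticity of $v(0)$ have bounded support. Then there are initial data with $\En(0)\le C\sqrt\eps\,|\log\eps|$. If $v(0)$ is a gradient in $\Omega_0$, there are initial data with $\En(0)\le C\eps^2$.
\end{theorem}

\begin{example}
Let $d=3$ and let $R>0$ solve the Rayleigh--Plesset equation
\[
R\ddot R+\frac32\dot R^2=-p_\infty-\frac{2\sigma}R
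\]
on $[0,T]$. Then $\Omega_t=\{|x|>R(t)\}$ and $v=R^2\dot R\,x/|x|^3$ satisfy (B3). For all data with $\En(0)\le\sqrt\eps$, radial or not, $|\psi|^2$ stays within $O(\eps^{1/4})$ of $\mathbf 1_{\{|x|>R(t)\}}$ in $L^1_{\rm loc}$. If $\dot R(0)=0$, then $R$ collapses in finite time when $p_\infty R(0)+2\sigma>0$, and grows without bound when $p_\infty R(0)+2\sigma<0$. The theorem follows both motions on any compact time interval before a collapse.
\end{example}

We make no claim beyond the first singularity or change of topology of the Euler flow. We also do not know whether $\eps^{2/5}$ can be replaced by a constant in case (B3).

Let us describe the proof. We differentiate a modulated Hamiltonian $\Mc$ in time. In the absence of dissipation, three difficulties appear.

The main one is that the flow strains the interface, and nothing relaxes its profile. This produces a term $\Dc$, the failure of equipartition of energy weighted by the normal strain. It is only of size $\sqrt\En$, so Gronwall's lemma does not apply. We show that $\Dc$ is a time derivative up to $O(\En+\delta_\eps)$. To do so we test the momentum equation with a vector field of size about $\eps$ and gradient of order one. This field must be centred on the actual interface, whose distance from $\Sigma_t$ may be much larger than $\eps$. We therefore build it as a nonlinear function of a smoothing of $\rho$.

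Second, $\Mc$ is coercive only up to a multiple of $\Vc$, and the natural estimate for the derivative of $\Vc$ needs a trace of the velocity, see \cite{FH}. We bound $\Vc$ instead by a small multiple of $\Ic$ and a weak norm of $\phi-\chi$.

Third, a bubble whose volume changes admits no divergence-free extension of $v$. We then need to bound the pressure carried by stray droplets inside the bubble. We do so by evaluating its time integral at a point that no droplet visits.

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects properties of the limit flow and of $\En$. Section \ref{sec:mod} computes the evolution of $\Mc$. The corrector is constructed in Section \ref{sec:corr}, and the pressure inside a bubble is estimated in Section \ref{sec:press}. Theorems \ref{thm:main} and \ref{thm:data} are proven in Section \ref{sec:proofs}.

\subsection{Notations}
We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, where $C$ may depend on $W$, $p_\infty$ and the Euler flow, but not on $\eps$, $\psi$ or $t$. We write $A\simeq B$ if the bound holds both ways. Throughout, $\eps$ is small. Integrals without a domain are over $\R^d$, and $\|\cdot\|_m$ is the $L^m$ norm. For a kernel $\eta$ we put $\eta_\eps=\eps^{-d}\eta(\cdot/\eps)$. We set $(\nabla v)_{kl}=\partial_kv_l$, $D_t=\partial_t+v\cdot\nabla$ and $\Lambda_v=\Lambda-av$. We fix a ball $\Bb$ containing $\{|s|\le4\ell\}$ at all times.

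\section{The limit flow and the error functional}\label{sec:prelim}

\subsection{The planar interface}
Let $\omega$ be a smooth function on $[0,\infty)$ with compact support, equal to $\operatorname{sgn}(1-a)\sqrt{2W(a)}$ on $[0,2]$. Let $\omega_+=\omega\mathbf 1_{[0,1]}$. Then $\omega'(0)>0>\omega'(1)$. The planar interface is the solution of
\[
q'=\omega(q),\qquad q(0)=\tfrac12 .
\]
We set $q(-\infty)=0$ and $q(+\infty)=1$, and fix $\mu>0$ such that $\min\{q,1-q\}\lesssim e^{-4\mu|z|}$. The pressure law is
\[
P(a)=\rho F'(\rho)-F(\rho)=\tfrac12aW'(a)-W(a).
\]
When no argument is shown, $W$, $P$, $\omega$ and their derivatives are evaluated at $a$. Assumption \ref{ass:W} gives
\begin{equation}\label{eq:elem}
\begin{gathered}
\min\{\phi,1-\phi\}+|(1-\rho)^2-(1-\phi)|\lesssim W,\qquad \rho\lesssim\phi+W,\\
|P|+\rho^2\lesssim W+\rho,\qquad |\omega|+|(a\omega)'|\lesssim a .
\end{gathered}
\end{equation}

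\subsection{Extension of the Euler flow}
\begin{lemma}\label{lem:ext}
The functions $v$ and $p$ have smooth extensions to $[0,T]\times\R^d$, compactly supported in case \emph{(D)}, with the following property. In cases \emph{(D)} and \emph{(B2)}, $\dv v=0$. In case \emph{(B3)},
\[
\dv v=\sum_im_i(t)\varphi_i(x)
\]
is a finite sum. Here $B_i$ is a ball, $\varphi_i\in C_c^\infty(B_i)$ has integral one, and $m_i$ is smooth and supported in an interval on which $4B_i\subset\{s<-\ell\}$.
\end{lemma}

\begin{proof}
Take any smooth extensions, compactly supported in case (D). Let $\mathcal J$ be the Jacobian of the normal coordinates. Solve $\partial_s(\mathcal J\zeta)=-\mathcal J\dv v$ with $\zeta=0$ for $s\ge0$, and add to $v$ a cut-off of $\zeta n$. Now $\dv v$ is compactly supported in $\Omega_t^c$. In cases (D) and (B2) it has integral zero, by the behaviour of $v$ at infinity.

Recall that on a bounded connected open set, the equation $\dv X=h$ has a linear solution operator taking test functions of integral zero to test functions \cite[Chapter III]{Galdi}. On a short time interval, we apply it on a fixed such set inside each component of $\Omega_t^c$. In case (B3) we first subtract from $\dv v$ a suitable multiple of a bump function. A partition of unity in time concludes the proof.
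\end{proof}

The pressure is not square integrable in the bubble cases, so we truncate it. In case (D) let $\tilde p=p$. Otherwise let $\tilde p=\theta\,(p-p_\infty)$ for a smooth cut-off $\theta$. In case (B3) it passes from $1$ to $0$ at $|x|\simeq\eps^{-1/2}$. In case (B2) it is a logarithmic cut-off between $|x|=\eps^{-1/8}$ and $|x|=\eps^{-1/4}$. By Assumption \ref{ass:E}, the functions $\tilde p$, $\nabla\tilde p$ and $D_t\tilde p$ are uniformly bounded, $\tilde p=p-p_\infty$ on $\Bb$, and
\begin{equation}\label{eq:ptilde}
\|\nabla(\tilde p-p)\|_2^2+\eps\|\tilde p\|_2^2+\eps\|D_t\tilde p\|_2^2\lesssim\delta_\eps .
\end{equation}
We define the normal strain $b$ and a vector field $Z$ by
\[
b=\xi\cdot(\nabla v)\xi,\qquad Z=(\nabla v+\nabla v^T)\xi-b\,\xi .
\]

\begin{lemma}\label{lem:geom}
One has $\frac{\mathrm d}{\mathrm dt}|\Sigma_t|=-\int_{\Sigma_t}b$. Moreover, $Z\cdot n=b$ and $\sigma\dv Z=D_tp$ on $\Sigma_t$.
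\end{lemma}

\begin{proof}
Since $\dv v=0$ near $\Sigma_t$, the tangential divergence of $v$ on $\Sigma_t$ is $-b$. This gives the first claim, and the second is immediate.

For the third we may replace $\xi$ by $n$, because $\vartheta'(0)=0$. We have $\nabla D_ts=D_tn+(\nabla v)n$, hence $n\cdot\nabla D_ts=b$ near $\Sigma_t$. As $D_ts$ vanishes on $\Sigma_t$, it follows that $\Delta D_ts=\dv(bn)$ there. On the other hand, using $\dv v=0$,
\[
\Delta D_ts=D_t\Delta s+\partial_kv_l\,\partial_ln_k+\dv((\nabla v)n)=D_t\Delta s+\dv\big((\nabla v+\nabla v^T)n\big).
\]
Thus $D_t\Delta s=-\dv Z$ on $\Sigma_t$. Finally, $D_t$ is tangent to the moving interface, so it may be applied to the relation $p=-\sigma\Delta s$.
\end{proof}

\subsection{Quantities controlled by $\En$}
Let $g=\eps\nabla a$, so that $\omega_+g=\eps\sigma\nabla\phi$. Then $\Ic=\eps^{-1}\|e\|_2^2$, where $e\ge0$ is given by
\[
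e^2=\tfrac12|g|^2+W-\omega_+\xi\cdot g=
\begin{cases}\frac12|g-\omega\xi|^2+(1-|\xi|^2)W&\text{if }a\le1,\\ \frac12|g|^2+W&\text{if }a>1.\end{cases}
\]
Since $1-|\xi|\simeq\min\{s^2,1\}$, we have
\begin{equation}\label{eq:e}
|g-\omega\xi|+(\rho-1)_++\big(\min\{|s|,1\}+\mathbf 1_{\{a>1\}}\big)\big(|g|+|\omega|+\sqrt W\big)\lesssim e .
\end{equation}
On $\{|s|\le4\ell\}$ we put
\[
r=g-\omega n,\qquad\text{so that}\quad|r|\lesssim e .
\]

From here to the end of Section \ref{sec:press} we assume $\En\le1$ at the times considered. As $|\int\xi\cdot\nabla\phi|\le\|\dv\xi\|_1$, this implies
\begin{equation}\label{eq:basic}
\int|g|^2+W\lesssim\eps,\qquad\int_K\rho\le C_K\quad\text{for bounded }K.
\end{equation}
Splitting the domain at $|s|=\sqrt\Vc$, we also find
\begin{equation}\label{eq:L1}
\|\phi-\chi\|_1\lesssim\sqrt\Vc .
\end{equation}

\begin{lemma}\label{lem:bulk}
For $w\in L^2\cap L^\infty$,
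\begin{equation}\label{eq:rhophi}
\int|w|\big(|\rho-\phi|+|\omega|\big)\lesssim\eps\|w\|_\infty+\big(\|w\|_\infty+\|w\|_2\big)\sqrt{\eps\Ic}.
\end{equation}
Moreover,
\begin{equation}\label{eq:far}
\int_{\{|s|\ge\ell/2\}}|\phi-\chi|+W\lesssim\eps\Ic+(\Ic+\Vc)^{\frac d{d-1}} .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:e} we have $|\rho-\phi|+|\omega|\lesssim\omega_++e\lesssim\omega_+|\xi|^2+e$. Then \eqref{eq:rhophi} follows from
\[
\int\omega_+|\xi|^2=\eps\int\xi\cdot\nabla\min\{a,1\}-\int_{\{a<1\}}\xi\cdot(g-\omega\xi)\lesssim\eps+\sqrt{\eps\Ic}.
\]
Next let $w=\theta(s)|\phi-\chi|$, where $\theta=0$ for $|s|\le\ell/4$ and $\theta=1$ for $|s|\ge\ell/2$. On $\{|s|\ge\ell/4\}$, \eqref{eq:e} gives $\eps|\nabla\phi|+W\lesssim e^2$. Hence $\|\nabla w\|_1\lesssim\Ic+\Vc$. On $\{|s|\ge\ell/2\}$, \eqref{eq:elem} gives $|\phi-\chi|\lesssim W+w^{d/(d-1)}$. The Sobolev inequality yields \eqref{eq:far}.
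\end{proof}

The next lemma controls $\Vc$ through the weak norm
\[
\Nc=\sup\Big\{\int(\phi-\chi)\varphi:\ \varphi\in C_c^1(\Bb),\ \|\varphi\|_{C^1}\le1\Big\}.
\]

\begin{lemma}\label{lem:interp}
For every $\beta>0$ there are $\iota,C_\beta>0$ such that $\En\le\iota$ implies
\[
\Vc\le\beta\Ic+C_\beta(\Nc^2+\eps).
\]
\end{lemma}

\begin{proof}
We use coordinates $x=y+sn(y)$, with $y\in\Sigma=\Sigma_t$ and $|s|<\ell$. All constants are uniform in $t$. Define
\[
h(y)=\int(\chi-\phi)\vartheta\dd s,\qquad H(y)=\int(\chi-\phi)\,s\,\vartheta\dd s\ge0,\qquad I(y)=\frac1\eps\int_{-\ell}^{\ell}e^2\dd s .
\]
The tangential gradient of $\phi$ is $O(\omega_+e/\eps)$, and $|s|\omega_+\lesssim e$. With \eqref{eq:basic} we get
\begin{equation}\label{eq:hH}
\|\nabla h\|_{L^1(\Sigma)}\lesssim\sqrt\Ic,\qquad\|\nabla H\|_{L^1(\Sigma)}+\|I\|_{L^1(\Sigma)}\lesssim\Ic .
\end{equation}

\textbf{Step 1.} We claim that $H(y)\lesssim h(y)^2+\eps$ whenever $I(y)\le c$, for a small constant $c$.

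We have $\eps\sigma\partial_s\phi=\omega_+(\omega_++n\cdot r)\ge-|r|^2/4$. So the negative variation of $\phi$ on such a fibre is at most $1/4$. Integrating $W\le e^2+\eps\sigma\vartheta\,\partial_s\phi$ by parts along the fibre gives $\int W\dd s\lesssim\eps$.

Suppose $|\phi-\chi|>1/2$ at some $s_1>0$. Then $\phi<3/4$ on $(-\ell,s_1)$. Hence $\chi-\phi\ge1/4$ on $(0,s_1)$, and $\chi-\phi\ge-CW$ on the rest of the fibre. It follows that $s_1\lesssim|h|+\eps$. The case $s_1<0$ is symmetric. At all other points $|\phi-\chi|\lesssim W$, and the claim follows.

\textbf{Step 2.} Let $\beta_1>0$ be small and let $\iota\ll\beta_1$. By Step 1 and Chebyshev's inequality,
\[
H\le H_0:=C\big(\beta_1^{-2}\|h\|_{L^1(\Sigma)}^2+\eps\big)
\]
outside a set of measure $\beta_1$. The Sobolev inequality for $(H-H_0)_+$ on each component of $\Sigma$, together with \eqref{eq:hH}, gives
\[
\int_\Sigma H\lesssim\beta_1^{1/(d-1)}\Ic+H_0 .
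\]
The embedding $W^{1,1}(\Sigma)\subset L^1(\Sigma)$ is compact, and the norm of $h$ in the dual of $C^1(\Sigma)$ is $O(\Nc)$. Hence $\|h\|_{L^1(\Sigma)}\le\beta_2\sqrt\Ic+C_{\beta_2}\Nc$ for every $\beta_2>0$. Finally, \eqref{eq:far} gives
\[
\Vc\lesssim\int_\Sigma H+\eps+\iota^{1/(d-1)}(\Ic+\Vc).
\]
It remains to choose $\beta_1$, then $\beta_2$, then $\iota$.
\end{proof}

\section{The modulated Hamiltonian}\label{sec:mod}
We use the polar factorization, see \cite{AM}:
\[
\eps\RE(\nabla\overline\psi\otimes\nabla\psi)=\Lambda\otimes\Lambda+\eps\nabla a\otimes\nabla a .
\]
It gives
\begin{equation}\label{eq:KI}
\Kc+\Ic=\int\frac12|(\sqrt\eps\nabla-iv)\psi|^2+\frac1\eps W+\sigma\phi\dv\xi .
\end{equation}
In particular $\En$ is continuous in time. Finite energy solutions satisfy the balance laws
\begin{equation}\label{eq:balance}
\begin{gathered}
\partial_t\rho+\dv j=0,\qquad\partial_tj+\dv\big(\Lambda\otimes\Lambda+\eps^{-1}g\otimes g\big)+\nabla\Pi=0,\\
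\Pi=\frac1\eps P+p_\infty\rho^2-\frac\eps4\Delta\rho .
\end{gathered}
\end{equation}
To derive them, one mollifies \eqref{eq:NLSeps} in $x$. The nonlinear terms pass to the limit because both $F'_\eps(\rho)\psi$ and $\nabla\psi$ lie in $L^2_{\rm loc}$. Apart from \eqref{eq:balance}, we only use the conservation of $\Hc_\eps$. Define
\[
\Mc=\Hc_\eps(\psi)-\int j\cdot v+\frac12\int\rho|v|^2-\int\tilde p\,(\rho-\chi)-\sigma|\Sigma_t|-p_\infty|\Omega_t^c|,
\]
where the last term is omitted in case (D), and
\begin{equation}\label{eq:D}
\Dc=\frac1\eps\int b\,\omega\;n\cdot r .
\end{equation}

\begin{proposition}\label{prop:mod}
One has
\begin{gather}
|\Mc-\Kc-\Ic|\lesssim\Vc+\delta_\eps+\sqrt{\delta_\eps\Ic},\label{eq:Mstatic}\\
\frac{\mathrm d}{\mathrm dt}\Mc=-\Dc-\int\Pi\dv v+O(\En+\delta_\eps).\label{eq:Mdyn}
\end{gather}
\end{proposition}

\begin{proof}
By \eqref{eq:rhophi} and \eqref{eq:ptilde},
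\begin{equation}\label{eq:replace}
\int\big(|\tilde p|+|D_t\tilde p|\big)|\rho-\phi|\lesssim\delta_\eps+\sqrt{\delta_\eps\Ic}.
\end{equation}
By \eqref{eq:elem} and \eqref{eq:basic}, $(1-\rho)^2=1-\phi+O(\eps)$ in $L^1$. Since $\int\chi\dv\xi=-|\Sigma_t|$, we obtain
\[
\Mc=\Kc+\Ic-\int(\phi-\chi)\big(\sigma\dv\xi+p_\infty+\tilde p\big)+O\big(\delta_\eps+\sqrt{\delta_\eps\Ic}\big).
\]
On $\Sigma_t$ the bracket in the integral equals $\sigma\Delta s+p=0$. It is therefore $O(\min\{|s|,1\})$, which proves \eqref{eq:Mstatic}.

We now test the momentum equation with $v$, and the continuity equation with $\frac12|v|^2-\tilde p$. In the bubble cases we first replace $\Pi$ by $\Pi-p_\infty$, and a cut-off at infinity is then justified by the decay of $v$. The resulting term $p_\infty\int\dv v$ cancels the derivative of $p_\infty|\Omega_t^c|$. Using also $\partial_t\chi+\dv(\chi v)=0$ and Lemma \ref{lem:geom}, we find
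\begin{multline}\label{eq:identity}
\frac{\mathrm d}{\mathrm dt}\Mc=-\int a\Lambda_v\cdot(D_tv+\nabla\tilde p)-\int\nabla v:\Lambda_v\otimes\Lambda_v-\int\Pi\dv v\\
-\frac1\eps\int\nabla v:g\otimes g+\sigma\int_{\Sigma_t}b-\int(\rho-\chi)D_t\tilde p .
\end{multline}
The field $D_tv+\nabla p$ vanishes in $\Omega_t$ and is $O(\min\{|s|,1\})$ outside. With $\rho\lesssim\phi+W$ and \eqref{eq:ptilde}, this gives $\|a(D_tv+\nabla\tilde p)\|_2^2\lesssim\Vc+\delta_\eps$. So the first two terms in \eqref{eq:identity} are $O(\En+\delta_\eps)$.

Next, $|g-\omega_+\xi|\lesssim e$, and hence
\[
g\otimes g=\omega_+(\xi\otimes g+g\otimes\xi)-\omega_+^2\,\xi\otimes\xi+O(e^2).
\]
Using \eqref{eq:e} once more,
\[
\nabla v:g\otimes g=\omega_+g\cdot Z+b\,\omega_+(\xi\cdot g-\omega_+)+O(e^2)=\eps\sigma Z\cdot\nabla\phi+b\,\omega\,n\cdot r+O(e^2).
\]
Moreover,
\[
-\int Z\cdot\nabla\phi=\int(\phi-\chi)\dv Z-\int_{\Sigma_t}b .
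\]
By \eqref{eq:replace}, the second line of \eqref{eq:identity} therefore equals
\[
-\Dc+\int(\phi-\chi)\big(\sigma\dv Z-D_t\tilde p\big)+O(\Ic+\delta_\eps).
\]
The last integral is $O(\Vc)$ by Lemma \ref{lem:geom}.
\end{proof}

\section{The interface corrector}\label{sec:corr}
The Cauchy--Schwarz inequality only gives $|\Dc|\lesssim\sqrt\Ic$. This section proves the following.

\begin{proposition}\label{prop:corr}
There is a Lipschitz function $\Cc(t)$ such that
\[
|\Cc|\lesssim\eps,\qquad\frac{\mathrm d}{\mathrm dt}\Cc=\Dc+O(\En+\delta_\eps).
\]
\end{proposition}

\subsection{Construction}
Let
\begin{equation}\label{eq:gamma}
\gamma(z)=\frac{2q'(z)}{q(z)^3}\int_{-\infty}^zq^2 .
\end{equation}
From $(\gamma q^3/q')'=2q^2$ and $q''=\omega'(q)q'$ we get
\begin{equation}\label{eq:ODE}
\Big(2\omega(q)-\frac12\big(\omega(q)+q\,\omega'(q)\big)\Big)\gamma+\frac12\,q\gamma'=\omega(q).
\end{equation}
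Let $\eta(y)$ be the multiple of $e^{-\mu\sqrt{1+|y|^2}}$ with integral one on $\R^d$. Then $|\nabla^m\eta|\le C_m\eta$. Put
\[
Q(z)=\int\eta(y)\,q(z+y_1)^2\dd y .
\]
This is an increasing diffeomorphism from $\R$ onto $(0,1)$. Define $\kappa$ on $(0,\infty)$ by
\[
\kappa(Q(z))=-\int_z^\infty\gamma,\qquad\kappa=0\ \text{ on }[1,\infty).
\]
The kernel decays more slowly than the tails of $q$. This makes $\kappa$ flat at $1$, as the next proof shows.

\begin{lemma}\label{lem:kappa}
The functions $\gamma$ and $\gamma'$ are bounded, and $q\lesssim Q$. Moreover, $\kappa\in C^3((0,\infty))$ and $|\kappa^{(m)}(u)|\lesssim u^{-m}$ for $m=1,2,3$.
\end{lemma}

\begin{proof}
Write $\gamma=2(q'/q)N$, where $N=q^{-2}\int_{-\infty}^zq^2$. We have $N\lesssim1+z_+$ and $N'=1-2(q'/q)N$. Also $q'/q$ is a smooth function of $q\in[0,1]$ that vanishes at $q=1$. Hence
\[
|\gamma|+|\gamma'|+|\gamma''|\lesssim(1+z_+)e^{-4\mu z_+}.
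\]
Let $\eta_1$ be the one-dimensional marginal of $\eta$, so that $Q'=\eta_1*(q^2)'$. We have $0<(q^2)'\lesssim e^{-4\mu|z|}$ and $|\eta_1'|\le\mu\eta_1$. Therefore
\[
Q'\simeq\eta_1\gtrsim e^{-\mu|z|},\qquad|Q''|+|Q'''|\lesssim Q' .
\]
As a marginal of a log-concave function, $\eta_1$ is log-concave. So $\int_{-\infty}^z\eta_1\simeq\eta_1(z)$ for $z\le0$, and thus $Q\simeq Q'$ there. In particular $q\lesssim Q$.

Differentiating $\kappa'(Q)=\gamma/Q'$ gives
\[
|\kappa^{(m)}(Q(z))|\lesssim(1+z_+)e^{-4\mu z_+}Q'(z)^{-m},\qquad m=1,2,3 .
\]
The right-hand side is $O(Q^{-m})$, and it tends to $0$ as $z\to+\infty$.
\end{proof}

We define
\begin{equation}\label{eq:Y}
\tr=\eps+\eta_\eps*\rho,\qquad k=\kappa(\tr),\qquad Y=\eps\,k\,b\,n,\qquad\Cc=\int Y\cdot(j-\rho v),
\end{equation}
and write $k_1=\eps\nabla k$ and $k_2=\eps^2\nabla^2k$. Since $|\eps^m\nabla^m\tr|\lesssim\tr$, Lemma \ref{lem:kappa} gives
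\begin{equation}\label{eq:k}
|k_1|+|k_2|+|\nabla Y|\lesssim1,\qquad|k|\lesssim\min\{|\log\eps|,\tr^{-1/2}\}.
\end{equation}
On a ball of radius $\eps$, the function $\tr$ is bounded below by a multiple of the mean of $\rho$ over that ball. Thus the integral of $\rho/\tr$ over any such ball is $O(\eps^d)$. Summing over balls,
\begin{equation}\label{eq:weight}
\int_\Bb\frac\rho\tr\lesssim1,\qquad\int\frac\rho\tr\,\big((1+|\cdot|^2)\eta\big)_\eps*h\lesssim\int h\quad\text{for all }h\ge0 .
\end{equation}
In particular,
\begin{equation}\label{eq:ak}
\|a(1+|k|)\|_{L^2(\Bb)}\lesssim1,\qquad\|aY\|_2\lesssim\eps .
\end{equation}

\subsection{Comparison with a planar interface}
At scale $\eps$, the modulus $a$ is close to a translate of $q$ or to one of the constants $0$ and $1$. The error is linear in $e$.

\begin{lemma}\label{lem:structure}
There is a fixed non-negative kernel $G\in L^1(\R^d)$ with the following property. Put $R=\eps+e+G_\eps*e$. For almost every $x$ with $|s(x)|\le\ell$ there is $z\in[-\infty,+\infty]$ such that
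\[
|a(x)-q(z)|+\int\eta(y)\,\big|\rho(x+\eps y)-q(z+y\cdot n(x))^2\big|\dd y\lesssim R(x).
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $\Theta_\tau$ be the flow of $\omega$ on $[0,1]$, so that $\Theta_\tau(q(z))=q(z+\tau)$. Since $\omega'(0)>0>\omega'(1)$, there is $c\in(0,\mu/4)$ such that
\begin{equation}\label{eq:contract}
0<\Theta_\tau'(u)\lesssim e^{-c|\tau|}\quad\text{if } u\ge\tfrac14,\ \tau\ge0,\quad\text{or if }u\le\tfrac34,\ \tau\le0 .
\end{equation}
Let $U:\R\to[0,1]$ be locally absolutely continuous, with $U'=\omega(U)+e_0$. We claim that, for some $z\in[-\infty,+\infty]$,
\begin{equation}\label{eq:1D}
|U(\tau)-q(z+\tau)|\lesssim e^{c|\tau|}\int_\R e^{-c|\tau'|}|e_0(\tau')|\dd\tau'\qquad\text{for all }\tau .
\end{equation}
We use the variation of constants formula
\begin{equation}\label{eq:voc}
U(\tau)-\Theta_{\tau-\tau_0}(U(\tau_0))=\int_{\tau_0}^\tau\Theta'_{\tau-\tau'}(U(\tau'))\,e_0(\tau')\dd\tau' .
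\end{equation}
If $U(\tau_0)\ge\frac12$ and $\tau\ge\tau_0$, the left-hand side is $O(\int_{\tau_0}^\tau|e_0|)$. Indeed, this is trivial if the integral exceeds $\frac14$. Otherwise $U\ge\frac14$ on $[\tau_0,\tau]$, because $\omega\ge0$ on $[0,1]$, and \eqref{eq:contract} applies. The same bound holds backwards if $U(\tau_0)\le\frac12$.

Assume $U(0)\ge\frac12$, the other case being symmetric. Let $\tau_0=\sup\{\tau\le0:U(\tau)\le\frac12\}$, with $\tau_0=-\infty$ if the set is empty, and let $z=-\tau_0$. For $\tau_0\le\tau\le0$, \eqref{eq:contract} and \eqref{eq:voc} give
\[
|U(\tau)-q(z+\tau)|\lesssim\int_{\tau_0}^\tau e^{-c(\tau-\tau')}|e_0(\tau')|\dd\tau' .
\]
When $\tau_0=-\infty$, this follows by sending the initial point in \eqref{eq:voc} to $-\infty$. For $\tau\le\tau_0$ the difference is $O(\int_\tau^{\tau_0}|e_0|)$. For $\tau\ge0$ it is $O(\int_0^\tau|e_0|+|U(0)-q(z)|)$. This proves \eqref{eq:1D}.

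\textbf{Step 2.} Choose coordinates $y=(y_1,y')$ with $y_1=y\cdot n(x)$, and let $u(y)=\min\{a(x+\eps y),1\}$. We have
\[
|\xi(x+\eps y)-n(x)|\le1-|\xi(x+\eps y)|+C\eps|y| .
\]
Hence \eqref{eq:e} gives
\[
\nabla u=\omega(u)\,n(x)+E,\qquad|E(y)|\lesssim e(x+\eps y)+\eps|y| .
\]
Let $G(y)=e^{-c|y|}(1+|y|^{1-d})$. Then $\int G|E|\lesssim R(x)$.

Let $U(y_1)$ be the mean of $u(y_1,\cdot)$ over $\{|y'|<1\}$. The gradient of $u$ in $y'$ is bounded by $|E|$. By Poincar\'e's inequality, for $L\ge1$,
\[
\int_{|y'|<L}|u(y_1,y')-U(y_1)|\dd y'\lesssim L^d\int_{|y'|<L}|E(y_1,y')|\dd y' .
\]
Taking $L=1$, we see that $U'=\omega(U)+e_0$ with $|e_0(y_1)|\lesssim\int_{|y'|<1}|E|\dd y'$. With $z$ from Step 1, we obtain
\begin{equation}\label{eq:ball}
\int_{|y|<L}|u(y)-q(z+y_1)|\dd y\lesssim L^de^{2cL}R(x).
\end{equation}
Since $2c<\mu$, these bounds can be summed against $\eta$. As $(\rho-1)_+\lesssim e$, this gives the estimate of the integral in the lemma.

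\textbf{Step 3.} On the unit ball consider $V(y)=\Theta_{-y_1}(u(y))$. It satisfies $|\nabla V|\lesssim|E|$ and $|V-q(z)|\lesssim|u-q(z+y_1)|$. If $x$ is a Lebesgue point of $a$, then $u(0)=V(0)$ differs from the mean of $V$ by $O(\int_{|y|<1}|y|^{1-d}|\nabla V|)$. With \eqref{eq:ball}, this gives $|u(0)-q(z)|\lesssim R(x)$. Finally, $|a(x)-u(0)|\lesssim e(x)$.
\end{proof}

Young's inequality gives
\begin{equation}\label{eq:R}
\|R\|_{L^2(\Bb)}^2\lesssim\eps(\eps+\Ic).
\end{equation}
The following vector will be the coefficient of $r$ when the stress is tested with $Y$:
\[
L=\omega\,\big(k_1+(n\cdot k_1)n\big)-\frac12(a\omega)'(n\cdot k_1)\,n+\frac12\,a\,k_2n .
\]

\begin{lemma}\label{lem:L}
Almost everywhere on $\{|s|\le\ell\}$,
\[
|L-\omega n|\lesssim R,\qquad|k|\,\omega^2\lesssim|\omega|+|\log\eps|\,R^2 .
\]
\end{lemma}

\begin{proof}
Let $z$ be given by Lemma \ref{lem:structure}, and evaluate $q$, $Q$ and $\gamma$ at $z$. Since $|\nabla^m\eta|\lesssim\eta$, there is a constant $C_1$ such that
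\[
|a-q|+|\tr-Q|+|\eps\nabla\tr-Q'n|+|\eps^2\nabla^2\tr-Q''\,n\otimes n|\le C_1R .
\]
If $Q<2C_1R$, then $a\lesssim R$, because $q\lesssim Q$. Both claims then follow from \eqref{eq:k} and $|L|+|\omega|\lesssim a$.

If $Q\ge2C_1R$, then $a\lesssim Q\simeq\tr$. So $|k\omega|\lesssim\tr\,|\kappa(\tr)|\lesssim1$, which gives the second claim. By Lemma \ref{lem:kappa}, the bound $|Q'|+|Q''|\lesssim Q$ and the identity $\kappa(Q)'=\gamma$,
\[
|k_1-\gamma n|+|k_2-\gamma'\,n\otimes n|\lesssim R/Q .
\]
The coefficients $\omega$, $(a\omega)'$ and $a$ in $L$ are Lipschitz functions of $a$, and they are $O(Q)$. Up to an error $O(R)$, we may therefore replace $k_1$ by $\gamma n$ and $k_2$ by $\gamma'n\otimes n$, and then $a$ by $q$. By \eqref{eq:ODE} the result is $\omega(q)n=\omega n+O(R)$.
\end{proof}

\subsection{Evolution of the corrector}
\begin{proof}[Proof of Proposition \ref{prop:corr}]
The bound $|\Cc|\lesssim\eps$ follows from \eqref{eq:ak}. By the continuity equation, the compactly supported field $Y$ is $C^1$ in time, and it is $C^3$ in space. So it may be used as a test function in \eqref{eq:balance}, which gives
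\begin{multline}\label{eq:Cdot}
\frac{\mathrm d}{\mathrm dt}\Cc=\int D_tY\cdot a\Lambda_v+\int\nabla Y:\Lambda_v\otimes\Lambda_v-\int Y\cdot\big(\rho D_tv+a\Lambda_v\cdot\nabla v\big)\\
+p_\infty\int\rho^2\dv Y+\mathcal Q,
\end{multline}
where, with $D=\dv Y$,
\[
\eps\mathcal Q=\int\nabla Y:g\otimes g+PD+\frac12\,a\,g\cdot\eps\nabla D .
\]

\textbf{Step 1: the transport terms.} The second and third terms in \eqref{eq:Cdot} are $O(\Kc+\eps)$, by \eqref{eq:k} and \eqref{eq:ak}. For the first one, write
\[
D_tY=\eps k\,D_t(bn)+bn\,\kappa'(\tr)\,\eps D_t\tr .
\]
The continuity equation gives
\[
D_t\tr(x)=-\int\nabla\eta_\eps(x-x')\cdot a(x')\Big(\Lambda_v(x')+a(x')\big(v(x')-v(x)\big)\Big)\dd x' .
\]
By the Cauchy--Schwarz inequality and $\rho\lesssim1+W$,
\[
|\eps D_t\tr|^2\lesssim\tr\,\Big(\eta_\eps*|\Lambda_v|^2+\eps^2+\eps^2(|\cdot|^2\eta)_\eps*W\Big).
\]
Since $|\kappa'(\tr)|\lesssim1/\tr$, \eqref{eq:weight} and \eqref{eq:ak} yield $\|aD_tY\|_2^2\lesssim\Kc+\eps^2$. So the first term is $O(\Kc+\eps^2)$.

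\textbf{Step 2: the term with $p_\infty$.} We have $|\eps\nabla\tr|^2\le4\tr\,\eta_\eps*|g|^2$. Hence $\|ak_1\|_2^2\lesssim\eps$, by \eqref{eq:weight} and \eqref{eq:basic}. With $\rho^2\lesssim\rho+W$ and $|D|\lesssim(|k_1|+\eps|\log\eps|)\mathbf 1_\Bb$, we get $\int\rho^2|D|\lesssim\sqrt\eps$. This is $O(\delta_\eps)$ in the bubble cases, and $p_\infty=0$ in case (D).

\textbf{Step 3: the capillary stress.} We substitute $g=\omega n+r$ in $\mathcal Q$. An integration by parts gives
\[
\frac12\int a\omega\;n\cdot\eps\nabla D=-\frac12\int D\Big((a\omega)'(\omega+n\cdot r)+\eps\,a\omega\,\Delta s\Big).
\]
For $a\le2$ we have the exact identity
\[
P-\tfrac12\,\omega\,(a\omega)'=-\omega^2 .
\]
For $a>2$ it holds up to $O(W)=O(e^2)$. Therefore
\begin{multline*}
\eps\mathcal Q=\int\omega^2\big(n\cdot(\nabla Y)n-D\big)-\frac\eps2\int a\omega D\,\Delta s\\
+\int r\cdot\Big(\omega(\nabla Y+\nabla Y^T)n-\frac12(a\omega)'Dn+\frac12\,a\,\eps\nabla D\Big)+O(\eps\Ic).
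\end{multline*}
From the definition of $Y$ and $(\nabla n)n=0$ we find
\[
n\cdot(\nabla Y)n-D=-\eps kb\,\Delta s .
\]
We also find, using \eqref{eq:elem}, that the vector multiplying $r$ equals $bL+O(\eps a(1+|k|))$. Recalling \eqref{eq:D}, we obtain
\[
|\mathcal Q-\Dc|\lesssim\Ic+\int_{\{|s|\le\ell\}}\Big(\frac1\eps\,e\,|L-\omega n|+a(1+|k|)\,e+|k|\omega^2+|\omega|\Big).
\]
By Lemma \ref{lem:L}, \eqref{eq:R}, \eqref{eq:ak} and \eqref{eq:rhophi}, the right-hand side is $O(\Ic+\eps)$.
\end{proof}

\section{The pressure inside a bubble}\label{sec:press}
This section concerns case (B3) only. The term $\int\Pi\dv v$ in \eqref{eq:Mdyn} lives in the vacuum region of the limit flow. It is not bounded by $\En$ at fixed time, because the solution may contain small droplets there, and $P$ vanishes only linearly at $a=1$. We estimate its time integral. Let $\En^*(t)=\sup_{[0,t]}\En$.

\begin{proposition}\label{prop:press}
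Let $\iota>0$ be small enough and suppose that $\En^*(t)\le\iota\,\eps^{2/5}$. Then
\[
\left|\int_0^t\!\!\int\Pi\dv v\right|\lesssim\int_0^t\En+\big(\iota^{1/4}+\sqrt\eps\big)\En^*(t),
\]
with a constant independent of $\iota$.
\end{proposition}

We need a weak-type estimate for the pressure.

\begin{lemma}\label{lem:weak}
Let $B$ be a ball and let $\varphi\in C_c^\infty(B)$ have integral one. Let $\pi$, $S$ and $X$ be smooth and satisfy $\nabla\pi=-\dv S-X$ in $2B$. Put $A=\|S\|_{L^1(2B)}+\|X\|_{L^1(2B)}$. Then, for all $\lambda>0$,
\[
\Big|\Big\{x\in B:\ \Big|\pi(x)-\int\varphi\pi\Big|>\lambda\Big\}\Big|\le C_{B,\varphi}\,\frac A\lambda .
\]
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(2B)$ equal $1$ on $\frac32B$, and put
\[
\pi_0=-\Delta^{-1}\dv\big(\dv(\theta S)+\theta X\big).
\]
By the Calder\'on--Zygmund theorem, $\pi_0$ is $O(A)$ in weak $L^1(B)$. By duality, $\int\varphi\pi_0=O(A)$. The function $\pi-\pi_0$ is harmonic in $\frac32B$, and its gradient is $O(A)$ in the dual of $C^3_c(\frac32B)$. By the mean value property, this gradient is $O(A)$ uniformly on $B$.
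\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:press}]
It suffices to treat one term $m(t)\varphi(x)$ of Lemma \ref{lem:ext}, with ball $B$, at times when $4B\subset\{s<-\ell\}$. We write $\En^*=\En^*(t)$. On $4B$ we have $\xi=0$ and $\chi=0$. So \eqref{eq:elem} and \eqref{eq:far} give
\begin{equation}\label{eq:vac}
\begin{gathered}
\int_{4B}|\Lambda|^2+\frac{|g|^2+W}\eps+\rho\lesssim\En,\qquad\int_{4B}\rho\lesssim\eps\En+\En^{3/2},\\
\int_{4B}|j|\lesssim\En\big(\sqrt\eps+\En^{1/4}\big).
\end{gathered}
\end{equation}
A bar denotes convolution with a standard radial mollifier supported in the ball of radius $\eps$. We write $\langle h\rangle(x)$ for the mean of $h$ over $B(x,\eps)$.

\textbf{Step 1: dry points.} Call $x\in B$ \emph{dry} at a given time if $\bar\rho(x)\le\frac12$. We claim that at dry points
\begin{equation}\label{eq:dry}
\langle\rho\rangle\lesssim\langle e^2\rangle,\qquad|\bar\Pi|\lesssim\eps^{-1}\langle e^2\rangle .
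\end{equation}
Since $\operatorname{dist}(a,\{0,1\})^2\lesssim W$, Poincar\'e's inequality yields $a_0\in\{0,1\}$ with $\langle|a-a_0|^2\rangle\lesssim\langle e^2\rangle$. If $a_0=0$, the first bound follows. If $a_0=1$, then $\bar\rho\le\frac12$ forces $\langle e^2\rangle\gtrsim1$, and the first bound follows again. The second is a consequence of the first, because $|\bar\Pi|\lesssim\eps^{-1}\langle W+\rho\rangle$ by \eqref{eq:elem}.

\textbf{Step 2: most points stay dry.} By the continuity equation and \eqref{eq:dry},
\[
\big|\partial_t\min\{\bar\rho,\tfrac12\}\big|\lesssim\eps^{-1}\langle e^2\rangle^{1/2}\langle|\Lambda|^2\rangle^{1/2}.
\]
By \eqref{eq:vac}, the integral of the right-hand side over $B$ is $O(\En/\sqrt\eps)$. For a time interval $I$ we deduce
\[
\int_B\sup_I\,\min\{\bar\rho,\tfrac12\}\dd x\lesssim\En^*+\frac{|I|\,\En^*}{\sqrt\eps}.
\]
We split the time interval into $O(1+\En^*/\sqrt\eps)$ intervals $I$, so short that at least half of the points of $B$ are dry throughout $I$.

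\textbf{Step 3: the pressure on one interval.} Let $\pi=\int_Im\bar\Pi\dd t$. By \eqref{eq:balance}, $\nabla\pi=-\dv S-X$, where
\[
S=\int_Im\,\big(\overline{\Lambda\otimes\Lambda}+\eps^{-1}\overline{g\otimes g}\big)\dd t,\qquad X=\big[m\bar\jmath\,\big]_{\partial I}-\int_Im'\,\bar\jmath\dd t .
\]
By \eqref{eq:vac}, the quantity $A$ of Lemma \ref{lem:weak} satisfies
\[
A\lesssim A_I:=\int_I\En+\En^*\big(\sqrt\eps+(\En^*)^{1/4}\big).
\]
By that lemma and Chebyshev's inequality, there is a point $x_0\in B$, dry throughout $I$, such that
\[
\Big|\pi(x_0)-\int\varphi\pi\Big|\lesssim A_I,\qquad\frac1\eps\int_I\langle e^2\rangle(x_0)\dd t\lesssim\int_I\En .
\]
Now \eqref{eq:dry} gives $|\pi(x_0)|\lesssim\int_I\En$, and hence $|\int\varphi\pi|\lesssim A_I$.

To remove the mollification, note that $\varphi-\bar\varphi=O(\eps)$ in $C^2$. Therefore
\[
\Big|\int\varphi(\Pi-\bar\Pi)\Big|\lesssim\int_{4B}W+\rho\lesssim\En .
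\]
We conclude that $|\int_Im\int\varphi\Pi|\lesssim A_I$. Summing over the intervals proves the proposition, since
\[
\Big(1+\frac{\En^*}{\sqrt\eps}\Big)\big(\sqrt\eps+(\En^*)^{1/4}\big)\lesssim\sqrt\eps+\iota^{1/4}\qquad\text{when }\En^*\le\iota\,\eps^{2/5}.\qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Convergence}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\iota>0$ be small. Put $\iota_\eps=\iota$ in cases (D) and (B2), and $\iota_\eps=\iota\,\eps^{2/5}$ in case (B3). Consider a time $t$ with $\En^*(t)\le\iota_\eps$.

We first estimate the weak norm. By \eqref{eq:L1} and \eqref{eq:rhophi},
\begin{equation}\label{eq:rhochi}
\|\rho-\chi\|_{L^1(K)}\le C_K\big(\sqrt\En+\eps\big)
\end{equation}
for bounded $K$. For $\varphi\in C_c^1(\Bb)$, the two continuity equations give
\[
\frac{\mathrm d}{\mathrm dt}\int(\rho-\chi)\varphi=\int a\Lambda_v\cdot\nabla\varphi+\int(\rho-\chi)\,v\cdot\nabla\varphi=O\big(\|\varphi\|_{C^1}(\sqrt\En+\eps)\big).
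\]
We integrate in time and replace $\rho$ by $\phi$ by means of \eqref{eq:rhophi}. This yields
\begin{equation}\label{eq:N}
\Nc(t)^2\lesssim\En(0)+\eps+\int_0^t\En .
\end{equation}

Next, fix $\beta$ in Lemma \ref{lem:interp} small compared with the constant in \eqref{eq:Mstatic}. For $\iota$ small enough, the two estimates give
\begin{equation}\label{eq:coercive}
\En\le2\Mc+C(\Nc^2+\delta_\eps).
\end{equation}
Also $\Mc(0)\lesssim\En(0)+\delta_\eps$, by \eqref{eq:Mstatic}. By Propositions \ref{prop:mod} and \ref{prop:corr}, the term $\Dc$ cancels in the derivative of $\Mc+\Cc$. The pressure term vanishes in cases (D) and (B2), and in case (B3) it is bounded by Proposition \ref{prop:press}. Hence
\[
\Mc(t)\le C\Big(\En(0)+\delta_\eps+\int_0^t\En\Big)+C\big(\iota^{1/4}+\sqrt\eps\big)\En^*(t).
\]
We combine this with \eqref{eq:N} and \eqref{eq:coercive}, and take the supremum in time. For $\iota$ and $\eps$ small, the last term is absorbed and we obtain
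\[
\En^*(t)\le C\Big(\En(0)+\delta_\eps+\int_0^t\En^*\Big).
\]
Gronwall's lemma gives $\En^*(t)\le C_0(\En(0)+\delta_\eps)$. If $c_0$ is small enough, this is at most $\iota_\eps/2$. In case (B3) we use here that $\sqrt\eps=o(\eps^{2/5})$. Since $\En$ is continuous, the bound extends to $[0,T']$. This proves \eqref{eq:main}.

The first two bounds in \eqref{eq:conv} follow from \eqref{eq:rhochi} and $j-\chi v=a\Lambda_v+(\rho-\chi)v$. The third follows from \eqref{eq:L1} and
\[
\int\Big(\frac\eps2|\nabla a|^2+\frac1\eps W\Big)\varphi-\sigma\int_{\Sigma_t}\varphi=\frac1\eps\int e^2\varphi-\sigma\int(\phi-\chi)\dv(\varphi\xi).\qedhere
\]
\end{proof}

\subsection{Construction of the data}
\begin{proof}[Proof of Theorem \ref{thm:data}]
In $\Omega_0$ write $v(0)=\nabla\Phi+w$, where $\Phi$ is smooth on $\R^d$ and $w\in C_c^\infty(\R^d;\R^d)$. In case (D) we take $\Phi$ compactly supported. In the bubble cases the decomposition exists because $v(0)$ is curl-free near infinity and, for $d=2$, has no circulation there. If $v(0)$ is a gradient we take $w=0$. We choose
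\[
\psi_0=q(s/\eps)\,e^{i\Phi/\sqrt\eps}\,u,
\]
where $u$ is Lipschitz, $|u|\le1$, and $u=1$ outside the support of $w$.

For $u=1$ the modulus is $q(s/\eps)$, and $e^2=(1-\vartheta)\,\omega^2$. The exponential decay of $\min\{q,1-q\}$ then gives $\Ic+\Vc\lesssim\eps^2$. For general $u$, let $\mathcal Z=\{|u|<1\}$ and $E_u=|(\sqrt\eps\nabla-iw)u|$. The modulus is unchanged outside $\mathcal Z$, and on $\mathcal Z$ we have $e^2\lesssim1+\eps E_u^2$. Moreover $|\Lambda_v|\le E_u+q(s/\eps)\,|v(0)-\nabla\Phi-w|$. Hence
\begin{equation}\label{eq:data}
\En(0)\lesssim\eps^2+\frac{|\mathcal Z|}\eps+\int E_u^2 .
\end{equation}
This settles the case $w=0$.

For $w\ne0$ we represent the vorticity by quantized vortices. Let $\zeta$ be the continuous function equal to $1$ on $[-\frac14,\frac14]$, equal to $0$ outside $(-\frac34,\frac34)$, and affine in between. For $(\alpha,\beta)\in\R^2$ put
\[
U(\alpha,\beta)=\sum_{m\in\Z}\zeta(\alpha-m)e^{im\beta},\qquad U^\eps=\frac U{\max\{|U|,\eps\}} .
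\]
The modulus $|U|$ is periodic with respect to $\Z\times2\pi\Z$. It is comparable to the distance from $(\frac12,\pi)+\Z\times2\pi\Z$. Moreover,
\[
|\partial_\alpha U^\eps|+|(\partial_\beta-i\alpha)U^\eps|\lesssim\frac1{\max\{|U|,\eps\}} .
\]
Let $\lambda=\eps^{1/4}$, $|\alpha_0|\le\frac14$ and $\beta_0\in[0,2\pi]$. Define
\[
u=\prod_{l=1}^du_l,\qquad u_l(x)=U^\eps\Big(\alpha_0+\frac{w_l(x)}\lambda,\ \beta_0+\frac{x_l}\lambda\Big).
\]
Then $u=1$ wherever $w=0$. Let $\mathbf e_l$ be the $l$-th coordinate vector. Since $\sqrt\eps=\lambda^2$,
\[
(\sqrt\eps\nabla-iw_l\mathbf e_l)u_l=\lambda\Big(\partial_\alpha U^\eps\,\nabla w_l+\mathbf e_l\,\big(\partial_\beta-i(\alpha-\alpha_0)\big)U^\eps\Big),
\]
and $E_u$ is bounded by the sum over $l$ of the moduli of these vectors.

At each fixed $x$, the mean of $E_u^2$ over $(\alpha_0,\beta_0)$ is therefore $O(\sqrt\eps\,|\log\eps|)$, and the mean of $\mathbf 1_{\mathcal Z}$ is $O(\eps^2)$. Both functions vanish outside the support of $w$. So for some $(\alpha_0,\beta_0)$ the right-hand side of \eqref{eq:data} is $O(\sqrt\eps\,|\log\eps|)$.
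\end{proof}

\end{document}
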